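\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\mathfrak h}
\newcommand{\st}{\mathfrak s}
\newcommand{\Sup}{\mathcal S}
\newcommand{\mm}{\mathbf m}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}

\title[Homogenization of quasistatic debonding]{Periodic homogenization of quasistatic debonding:\\ Griffith's criterion and a law for facets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the quasistatic debonding of a two-dimensional membrane from a substrate with periodic toughness, governed by Griffith's criterion. We characterize the limits of stable configurations as the period vanishes. We then prove that the evolution converges for generic data, with no convexity assumption on the geometry and no monotonicity assumption on the load. The limit law has two parts: Griffith's criterion with an anisotropic effective toughness, and a condition on the points and facets of the front with rational normal. The second part cannot be dropped. We exhibit media in which straight fronts of every orientation withstand a fixed load, while bounded glued regions detach completely under an arbitrarily smaller one.
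\end{abstract}

\maketitle
\tableofcontents

\renewcommand{\theequation}{I.\arabic{equation}}
\section*{Introduction}

The debonding of a membrane from a substrate is one of the simplest models in which the shape of a front is an unknown of Griffith's theory. Its quasistatic evolution was studied in a relaxed form by Bucur, Buttazzo and Lux \cite{BBL}. Maggiorelli, Riva and Tolotti \cite{MRT} recast it as an evolutionary one-phase Bernoulli problem \cite{AC} and obtained energetic solutions among open sets; see also \cite{Riva}. Their model allows the toughness to vary from point to point. This is of direct mechanical interest, since a fine pattern of adhesion can make a film much harder to peel, and can make its resistance depend on the direction \cite{XPRB}. The basic question is which macroscopic law such a pattern produces. The usual answer in mechanics is Griffith's criterion with an \emph{effective toughness}, measured by driving a straight front through the medium \cite{HHBB}. In this paper we determine the macroscopic law for every continuous periodic toughness in the physical dimension two, and we find that the usual answer is incomplete.

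Let us describe the problem formally; precise definitions are in Section~\ref{sec:setting}. The membrane occupies $\Omega\subset\R^2$, and a displacement $w(t)>0$ is prescribed on $\partial\Omega$. The displacement $u_\eps(t)$ is harmonic in the debonded region $A_\eps(t)$ and vanishes elsewhere. Given a periodic toughness $\kappa$, stability in the sense of Griffith reads
\begin{equation}\label{eq:griffith}
\tfrac12|\nabla u_\eps(t,x)|^2\le\kappa(x/\eps)\qquad\text{on }\Omega\cap\partial A_\eps(t).
\end{equation}
The region $A_\eps(t)$ cannot shrink, and it grows only as much as \eqref{eq:griffith} forces it to. This selection rule is the one of the obstacle solutions of Feldman, Kim and Po\v z\'ar \cite{FKP}. It replaces the global minimality used in \cite{BBL,MRT}, which is not suited to our question: as $\eps\to0$, global minimisers see only the average of $\kappa$. Compare \cite{GP} for the corresponding fact in fracture.

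The homogenization of \eqref{eq:griffith} has been studied mainly in connection with contact angle hysteresis, starting from Caffarelli and Lee \cite{CL} and Kim \cite{Kim}. The work closest to ours is that of Feldman \cite{Feldman}, which follows the analysis of a lattice model by Feldman and Smart \cite{FS}. It shows that straight fronts with normal $e$ are pinned up to a threshold, which we write as $\kappa_{\rm eff}(e)$, and that limits of stable configurations satisfy
\begin{equation}\label{eq:naive}
\tfrac12|\nabla u|^2\le\kappa_{\rm eff}\big(\nabla u/|\nabla u|\big)\qquad\text{on the front}.
\end{equation}
It also shows that, in the plane, $\kappa_{\rm eff}$ is continuous at irrational directions and may jump at rational ones, and it identifies the limit of the least stable configuration in a convex setting. Related results concern a boundary value problem with an oscillating Neumann condition \cite{FH}, single defects \cite{FK}, and the structure of extremal solutions \cite{AFS}. For general periodic media without convexity, to our knowledge, neither the existence of the limit nor its law was known, even for a load that is constant in time.

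We prove three results. First, a configuration is a limit of stable ones along some sequence $\eps_n\to0$ if and only if it is so along all of them. This happens if and only if it satisfies \eqref{eq:naive} together with a \emph{facet condition} (Theorem~\ref{thm:static}). The latter expresses that a front with rational normal is made of microscopic terraces, and that the kinks joining them have to be pinned as well. Second, for generic data, $u_\eps(t)$ converges to the least irreversible evolution satisfying these two conditions (Theorem~\ref{thm:evolution}). Third, the facet condition does not follow from \eqref{eq:naive}, and $\kappa_{\rm eff}$ can overestimate the load carried by a glued region by an arbitrarily large factor (Theorem~\ref{thm:example}).

The main difficulty is to build a stable front near a macroscopic one. The macroscopic front has no known regularity, and the directions in which microscopic fronts cannot be bent may be dense. We avoid a direct construction. We confine the microscopic front by an artificial obstacle and prove that it never reaches the obstacle. Contacts with irrational normal are excluded by bending an ordered family of plane-like fronts. This idea is taken from \cite{Feldman}, although we implement it by a different compactness argument. Only countably many normals remain, so Baire's theorem produces a \emph{flat} contact, which the facet condition excludes. This step is in the spirit of the flattening arguments for crystalline flows \cite{GG}.

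We do not treat dimensions $d\ge3$, discontinuous toughness, or fronts that meet a traction-free part of $\partial\Omega$.

\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{sec:prelim} collects elementary facts on supersolutions. Section~\ref{sec:setting} contains the definitions, the main results and the counterexample. In Section~\ref{sec:properties} we show that limits of stable states satisfy the effective law. In Section~\ref{sec:construction} we prove the converse and deduce the convergence of the evolutions.

\renewcommand{\theequation}{\thesection.\arabic{equation}}
\section{Notations and preliminaries}\label{sec:prelim}

For a closed set $E\subseteq\R^2$ we write $E^\sigma:=\{\dist(\cdot,E)\le\sigma\}$. A closed set is \emph{$\sigma$-thick} if it is a union of closed discs of radius $\sigma$. Closed sets converge when their distance functions converge pointwise in $[0,\infty]$. This convergence is metrizable and compact, and it preserves $\sigma$-thickness.

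A unit vector $e$ is \emph{rational} if it is parallel to a vector of $\Z^2$. Once $e$ is fixed, $(x_1,x_2)$ denote the positively oriented orthonormal coordinates with $x_2=x\cdot e$. The words left, right and horizontal refer to these coordinates, while $\Z^2$ always denotes the original lattice.

We use Liouville's theorem in the following form. If $f\in C(\R^2)$ is bounded above, subharmonic in $\{f>0\}$ and non-positive somewhere, then $f\le0$.

\subsection{Supersolutions of the one-phase problem}
Let $G$ be open and let $u\in C(G)$ be non-negative. A vector $\zeta$ is a \emph{subgradient} of $u$ at a zero $x$ if $u(x+\xi)\ge\zeta\cdot\xi-o(|\xi|)$. For $f\in C(G)$, we write $u\in\Sup(G,f)$ if $u$ is superharmonic in $\{u>0\}$ and $|\zeta|\le f(x)$ for every subgradient $\zeta$ at every zero $x$. The minimum of two elements of $\Sup(G,f)$ belongs to $\Sup(G,f)$.

\begin{lemma}\label{lem:touch}
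Let $u_n\ge0$ be continuous and superharmonic in $\{u_n>0\}$, with $u_n\to u$ locally uniformly in $G$. Let $\zeta\neq0$ be a subgradient of $u$ at a zero $x$, let $\theta\in(0,1)$, and let $\eps_n\to0$. Then there are zeros $x^n\to x$ of $u_n$, vectors $\zeta_n\to\theta\zeta$ and radii $r_n$ with $\eps_n/r_n\to0$, such that
\[
u_n(x^n+\xi)\ge\zeta_n\cdot\xi-C|\xi|^2/r_n\qquad\text{for }|\xi|\le r_n/2 .
\]
In particular, $\Sup(G,f)$ is closed under locally uniform convergence.
\end{lemma}
\begin{proof}
Let $e=\zeta/|\zeta|$. For small $\eta>0$, the strictly subharmonic function $\varphi(y)=\theta|\zeta|y_2+\eta(2y_2^2-y_1^2)$ satisfies $\varphi<|\zeta|y_2^+$ on $\overline B_1\setminus\{0\}$. If $r_n\to0$ slowly enough, the functions $\tilde u_n=u_n(x+r_n\,\cdot)/r_n$ satisfy $\tilde u_n\ge|\zeta|y_2^+-o(1)$ on $\overline B_1$ and $\tilde u_n(0)\to0$. Hence the minimum points $y^n$ of $\tilde u_n-\varphi$ on $\overline B_1$ tend to $0$. Superharmonicity forces $\tilde u_n(y^n)=0$. Thus $\tilde u_n\ge\varphi-\varphi(y^n)$, which gives the claim.
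\end{proof}

\begin{lemma}\label{lem:lip}
Let $u\in C(G)$ be non-negative, and positive and harmonic in $B_d(x)\subseteq G$. If $u$ vanishes at $y\in G\cap\partial B_d(x)$, then it has a subgradient at $y$ of length at least $c\,u(x)/d\ge c'|\nabla u(x)|$, with $c,c'>0$ universal. Consequently, a locally bounded family in $\Sup(G,C)$, whose elements are harmonic where positive, is locally equi-Lipschitz.
\end{lemma}
\begin{proof}
Use Harnack's inequality in $B_{d/2}(x)$, a logarithmic barrier in $B_d(x)\setminus B_{d/2}(x)$, and the interior gradient estimate.
\end{proof}

Let $h\ge0$ be locally Lipschitz, harmonic where positive, and zero on a closed disc $B$. At a point $x\in\partial B$ with outer normal $\nu$, one has the classical expansion
\begin{equation}\label{eq:expansion}
h(x+\xi)=\beta\,(\xi\cdot\nu)^++o(|\xi|)\qquad\text{for some }\beta\ge0,
\end{equation}
see \cite[Lemma 11.17]{CS}. We set $|\nabla h|(x):=\beta$. This is the largest length of a subgradient at $x$.

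\begin{lemma}\label{lem:usc}
Let $D_n\to D$ be $\sigma$-thick sets. Let $h_n\ge0$ be continuous on discs invading $\R^2$, locally uniformly bounded, zero on $D_n$ and harmonic off $D_n$. Then a subsequence converges locally uniformly to a locally Lipschitz function $h$, zero on $D$ and harmonic off $D$. If $x^n\in\partial D_n$ and $x^n\to x$, then along this subsequence
\[
\limsup_n|\nabla h_n|(x^n)\le|\nabla h|(x).
\]
\end{lemma}
\begin{proof}
Logarithmic barriers give $h_n\le C\dist(\cdot,D_n)$ locally, so the $h_n$ are locally equi-Lipschitz. Let $B_n\subseteq D_n$ be a disc with centre $c_n$ and radius $\sigma$ such that $x^n\in\partial B_n$. Set $\Gamma_n=\sigma\log(|\cdot-c_n|/\sigma)$ and $\beta=|\nabla h|(x)$. We may assume that $c_n$ converges. Given $\eta>0$, \eqref{eq:expansion} yields $h_n-\beta\Gamma_n\le\eta r$ in $B_r(x^n)\setminus B_n$, for small $r$ and then large $n$. This difference is subharmonic there and vanishes on $\partial B_n$. We compare it with the logarithmic barrier of the disc of radius $r/4$ contained in $B_n$ and tangent at $x^n$, and obtain $|\nabla h_n|(x^n)\le\beta+C\eta$.
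\end{proof}

\subsection{States}
Throughout, $\Omega\subset\R^2$ is a bounded connected Lipschitz domain. Let $w\in C(\partial\Omega)$ be positive. A \emph{state with datum $w$} is a non-negative $v\in C(\overline\Omega)$ which equals $w$ on $\partial\Omega$ and is harmonic in $\Omega\cap\{v>0\}$. Its \emph{glued region} is the compact set $Z(v):=\{v=0\}\subset\Omega$.

For a compact set $Z\subset\Omega$, we denote by $\hh_{Z,w}$ the state with datum $w$ which vanishes on $Z$ and is harmonic in $\Omega\setminus Z$, when it exists. It exists if $Z$ is $\sigma$-thick. The maximum principle gives
\begin{equation}\label{eq:comp}
Z'\subseteq Z\quad\Longrightarrow\quad\hh_{Z,w}\le\max_{\partial\Omega}(w/w')\,\hh_{Z',w'}.
\end{equation}

\begin{lemma}\label{lem:replace}
Let $u\in C(\overline\Omega)$ be non-negative and superharmonic where positive, with $u\ge w$ on $\partial\Omega$. Then $\hh=\hh_{\{u=0\},w}$ exists, $\hh\le u$, and $u$ vanishes on $\Omega\cap\partial\{\hh>0\}$. In particular, $u\in\Sup(G,f)$ implies $\hh\in\Sup(G,f)$ for $G\subseteq\Omega$ and $f\ge0$.
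\end{lemma}
\begin{proof}
Perron's solution in $\{u>0\}$ lies between $0$ and $u$, so it is continuous at the zeros of $u$. The rest follows from the strong maximum principle.
\end{proof}

\section{Setting and main results}\label{sec:setting}

Let $\kappa\in C(\R^2)$ be positive and $\Z^2$-periodic. We set
\[
Q:=\sqrt{2\kappa},\qquad Q_\eps:=Q(\cdot/\eps),\qquad\omega(\sigma):=\max_{|x-y|\le\sigma}Q(x)/Q(y),
\]
so that $\omega(\sigma)\to1$ as $\sigma\to0$. For $\eps>0$, a state is \emph{$\eps$-stable} if it belongs to $\Sup(\Omega,Q_\eps)$. This is the viscosity form of \eqref{eq:griffith}.

The limit law is expressed through cell problems. A \emph{profile} with normal $e$ is a set $D$ which, for some $\sigma,H>0$, is $\sigma$-thick and satisfies
\begin{equation}\label{eq:profile}
\{y_2\le-H\}\subseteq D\subseteq\{y_2\le H\}.
\end{equation}
Let $h_D$ be the continuous function which vanishes on $D$, is harmonic off $D$, and satisfies $(y_2-H)^+\le h_D\le(y_2+H)^+$. It exists by Perron's method and is unique by Liouville's theorem. We define the \emph{strength} of $D$ and the \emph{effective toughness} by
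\begin{equation}\label{eq:keff}
\st(D):=\inf_{\partial D}\frac{Q}{|\nabla h_D|},\qquad Q^*(e):=\sup_D\st(D),\qquad\kappa_{\rm eff}(e):=\tfrac12Q^*(e)^2,
\end{equation}
where the supremum runs over all profiles with normal $e$. For $0<\alpha<\st(D)$, the functions $\eps\alpha h_D(\cdot/\eps)\in\Sup(\R^2,Q_\eps)$ converge to $\alpha x_2^+$. Lemma~\ref{lem:touch} therefore gives $Q^*\le\max Q$, while half-planes give $Q^*\ge\min Q$.

Now let $e$ be rational. A \emph{terrace} is a profile that is invariant under a non-zero horizontal lattice translation. A \emph{kink} from a terrace $P$ to a terrace $P'$ is a profile which, for some $L$, coincides with $P$ in $\{y_1\le-L\}$ and with $P'$ in $\{y_1\ge L\}$.

\begin{defi}
A \emph{chain} consists of nodes $s_0\le\dots\le s_m$ in $\R$, with $m\ge1$, of terraces $P_0,\dots,P_m$, and of kinks $K_i$ from $P_{i-1}$ to $P_i$. It \emph{sustains} a function $\alpha$ if $\st(K_i)\ge\alpha$ on $[s_{i-1},s_i]$ for $i=1,\dots,m$. It is \emph{closed on the right} if $P_m=P_{m-1}+k$ for some $k\in\Z^2$ with $k\cdot e<0$. It is \emph{closed on the left} if $P_0=P_1+k$ for some such $k$.
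\end{defi}

At a closed end, the outermost kink can be repeated to form a descending staircase. This is how a facet of the glued region can terminate.

\begin{defi}\label{def:eff}
A state $v$ is \emph{$0$-stable} if the following conditions hold.
\begin{itemize}
\item[\textup{(GC)}] Every subgradient $\zeta\ne0$ at a zero of $v$ satisfies $|\zeta|\le Q^*(\zeta/|\zeta|)$.
\item[\textup{(FC)}] Let $e$ be rational and, for any choice of the origin, let $I=[a,b]\times\{0\}\subset\Omega$, $a<b$, be a segment containing a zero of $v$. Suppose that $v\ge\alpha(x_1)x_2$ near $I$, with $\alpha$ continuous and positive. Then for every $\theta\in(0,1)$ there is a chain with nodes in $[a,b]$ which sustains $\theta\alpha$ and has the following two properties:
\begin{itemize}
\item it is closed on the left, or else $s_0=a$ and $v(a,0)=0$;
\item it is closed on the right, or else $s_m=b$ and $v(b,0)=0$.
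\end{itemize}
\end{itemize}
\end{defi}

Condition (GC) is Griffith's criterion \eqref{eq:naive}, and (FC) is the facet condition.

\begin{teo}\label{thm:static}
For a state $v$ the following are equivalent:
\begin{enumerate}
\item $v$ is the uniform limit of $\eps_n$-stable states for some sequence $\eps_n\to0$;
\item $v$ is $0$-stable;
\item there are $\eps$-stable states $v_\eps$, $\eps>0$, with $v_\eps\to v$ uniformly as $\eps\to0$.
\end{enumerate}
\end{teo}

We turn to evolutions. The \emph{data} are a positive load $w\in C([0,T]\times\partial\Omega)$ and a compact initial glued region $Z_0\subset\Omega$, such that every component of $\Omega\setminus Z_0$ reaches $\partial\Omega$.

\begin{defi}\label{def:evol}
Let $\eps\ge0$. A family $(u(t))_{t\in[0,T]}$ is \emph{admissible} if each $u(t)$ is an $\eps$-stable state with datum $w(t)$, and $Z(u(t))\subseteq Z(u(s))\subseteq Z_0$ for $s\le t$. The \emph{Griffith evolution} $u_\eps$ is the pointwise least admissible family. Its debonded region is $A_\eps(t):=\Omega\setminus Z(u_\eps(t))$.
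\end{defi}

\begin{prop}\label{prop:exist}
The Griffith evolution exists for every $\eps\ge0$.
\end{prop}
\begin{proof}
The $\eps$-stable states are closed under uniform convergence to a state. For $\eps>0$ this is Lemma~\ref{lem:touch}, and for $\eps=0$ it follows from Theorem~\ref{thm:static} by a diagonal argument.

If $v_1,v_2$ are $\eps$-stable with datum $w$, then so is $\hh=\hh_{Z(v_1)\cup Z(v_2),w}$. Indeed, by Lemma~\ref{lem:replace}, at each point of $\Omega\cap\partial\{\hh>0\}$ some $v_i\ge\hh$ vanishes. Subgradients of $\hh$ at that point are subgradients of $v_i$, and a chain provided by (FC) for $v_i$ also serves for $\hh$.

The admissible families are therefore directed downwards, and $t\mapsto\hh_{\emptyset,w(t)}$ is one of them. Their values at time $t$ are equicontinuous. In the interior this follows from Lemma~\ref{lem:lip}. Near $\partial\Omega$ it holds because they lie between $\hh_{Z_0^r,w(t)}$ and $\hh_{\emptyset,w(t)}$ for a small $r>0$. So their infimum is a uniform limit, and it is an $\eps$-stable state with glued region in $Z_0$. By \eqref{eq:comp}, irreversibility is equivalent to
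\begin{equation}\label{eq:irr}
u(s)\le(\max w/\min w)\,u(t)\qquad\text{for }s\le t,
\end{equation}
and this inequality passes to the infimum.
\end{proof}

\begin{remark}
Minimality is the weak form of the rule that a front does not advance below threshold. Let $\eps>0$ and let $N$ be a disc with $\overline N\subseteq Z(u_\eps(s))$. Suppose that $\phi\in C(\overline N)\cap\Sup(N,Q_\eps)$ satisfies $\phi\ge u_\eps(\tau)$ on $\partial N$ for all $\tau\in[s,t]$. Then $u_\eps(t)\le\phi$ in $N$. Indeed, taking the minimum with $\phi$ at these times and applying Lemma~\ref{lem:replace} gives another admissible family.
\end{remark}

We write $(w,Z_0)\prec(w',Z_0')$ if $w<w'$ and $Z_0'\subseteq\inter Z_0$.

\begin{teo}\label{thm:evolution}
\begin{itemize}
\item[(a)] Let $u_\eps$ and $u'_\eps$ be the Griffith evolutions with data $(w,Z_0)\prec(w',Z_0')$. Then $\liminf_{\eps\to0}u_\eps(t)\ge u_0(t)$ for every $t$. Moreover, there is $\eps_0>0$ such that $u_\eps(t)\le u_0'(t)$ for all $\eps\in(0,\eps_0)$ and all $t$.
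\item[(b)] Let $(w^\lambda,Z_0^\lambda)$, with $\lambda$ in an open interval, be a $\prec$-increasing family of data with $w^\lambda$ continuous in $\lambda$. For all but countably many $\lambda$, and then for all but countably many $t$, we have
\[
u^\lambda_\eps(t)\to u^\lambda_0(t)\ \text{ uniformly in }\overline\Omega,\qquad|A^\lambda_\eps(t)\,\triangle\,A^\lambda_0(t)|\to0\qquad\text{as }\eps\to0 .
\]
\end{itemize}
\end{teo}

The exceptional values come from the discontinuities of the limit evolution in $\lambda$ and $t$. For a load that is constant in time, we obtain the homogenization of Perron's minimal supersolution.

\begin{cor}\label{cor:perron}
Let $w\in C(\partial\Omega)$ be positive. For all but countably many $\lambda>0$, the least $\eps$-stable state with datum $\lambda w$ converges uniformly to the least $0$-stable state with that datum.
\end{cor}

\subsection{A medium in which the effective toughness does not govern debonding}

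\begin{teo}\label{thm:example}
Let $Z_0\subset\Omega$ be compact and let $\lambda>0$. There is a smooth, positive, periodic toughness with the following properties:
\begin{itemize}
\item[(a)] $Q^*(e)\ge1/5$ for every $e$;
\item[(b)] for all small $\eps>0$, every $\eps$-stable state $u$ with $u\ge\lambda$ on $\partial\Omega$ and $Z(u)\subseteq Z_0$ has $Z(u)=\emptyset$.
\end{itemize}
\end{teo}

To see what this means, take a closed disc $B\subset\inter Z_0$ and a small $\lambda$. The slope of $\hh_{B,2\lambda}$ on $\partial B$ is of order $\lambda$, so (GC) holds with an arbitrarily large margin and predicts that nothing moves. Yet for all small $\eps$, the Griffith evolution with data $(2\lambda,B)$ debonds completely at once. By Theorem~\ref{thm:static}, the state $\hh_{B,2\lambda}$ violates (FC).

\begin{proof}
In this proof we use the standard coordinates. Consider the half-strips with round ends
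\[
S_+=\big((-\infty,0]\times\{0\}\big)^1,\qquad S_-=\big([0,\infty)\times\{\tfrac12\}\big)^1,
\]
and the network $\Sigma=(\partial S_+\cup\partial S_-)+\Z^2$. It consists of the lines $y_2\in\frac12\Z$, of right half-circles with endpoints at integer heights, and of left half-circles with endpoints at heights in $\frac12+\Z$. For $\rho\in(0,1)$, let $Q^\rho$ be smooth and periodic, with $\rho\le Q^\rho\le1$, with $Q^\rho=1$ on $\Sigma$, and with $Q^\rho=\rho$ where $\dist(\cdot,\Sigma)\ge\rho$. We take $Q=Q^\rho$ with $\rho$ small.

(a) Suppose that the first component of $e$ is non-negative, and let
\[
D=\bigcup\{S_++k:\ k\in\Z^2,\ k\cdot e\le0\}.
\]
Only finitely many distinct traces of these sets appear in a bounded region. Hence $D$ is closed and $1$-thick, and $\partial D\subseteq\Sigma$. Moreover $\{y\cdot e\le-1\}\subseteq D\subseteq\{y\cdot e\le1\}$. If $\overline B_1(c)\subseteq D$, then $h_D\le3$ on $B_2(c)$, so $h_D\le3\log|y-c|/\log2$ on the annulus. Thus $|\nabla h_D|\le5$ on $\partial D$, and $\st(D)\ge1/5$. For the other directions we use $S_-$.

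(b) Suppose that the claim fails for every $\rho$. Then there are $\rho_n,\eps_n\to0$ and corresponding stable states $u_n$ with $\emptyset\ne Z(u_n)\subseteq Z_0$. Let $Y_n=Z(u_n)/\eps_n$ and $m_n=\max_{Y_n}y_2$. The maximum principle in $\Omega\cap\{x_2>\eps_nm_n\}$ gives
\[
u_n\ge\alpha\,(x_2-\eps_nm_n),\qquad\alpha:=\lambda/\operatorname{diam}\Omega .
\]
Let $l_n\in\frac12\Z$ be closest to $m_n$. Along a subsequence, $m_n-l_n\to\mu$. We assume that $l_n\in\Z$; in the other case, exchange left and right below. If $\mu\ne0$ or $m_n<l_n-\rho_n$, let $X_n$ be a highest point of $Y_n$. Otherwise, let $X_n$ be a leftmost point of $Y_n\cap\{y_2\ge l_n-\rho_n\}$.

By Lemma~\ref{lem:lip}, a subsequence of $U_n=u_n(\eps_n(X_n+\cdot))/\eps_n$ converges to a Lipschitz function $U$. It is harmonic where positive, with $U(0)=0$ and $U\ge\alpha y_2$. We may also assume that $\Sigma-X_n$ converges to a translate $\Sigma'$ of $\Sigma$.

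A half-circle of $\Sigma'$ through the origin either is transversal to the horizontal axis, or ends at the origin and lies to its right. Hence there is a small open sector $V$, with vertex $0$ and containing an initial part of the negative horizontal axis, which meets $\Sigma'$ at most along that axis, and only if $\mu=0$. By the choice of $X_n$, any zeros of $U_n$ that converge to a point of $V$ are eventually at distance at least $\rho_n$ from $\Sigma-X_n$. Their subgradients therefore have length at most $\rho_n$. By Lemma~\ref{lem:touch}, $U$ has no non-zero subgradient at its zeros in $V$. Since $V$ is connected and $U>0$ in its upper half, Lemma~\ref{lem:lip} gives $U>0$ in $V$.

So, near the origin, $U$ is positive and harmonic in a sector of opening $\pi+\delta$ with $\delta>0$. It follows that $U\ge c|y|^{\pi/(\pi+\delta)}$ along the bisector. This contradicts the Lipschitz bound.
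\end{proof}

\section{Properties of limits of stable states}\label{sec:properties}

In this section we prove that (1) implies (2) in Theorem~\ref{thm:static}. We begin with two lemmas on the strength, for a fixed normal $e$.

Let $\alpha>0$. A closed set $Z$ is \emph{$\alpha$-pinned} if there is $U\in\Sup(\R^2,Q)$ which vanishes on $Z$, is superharmonic off $Z$, and satisfies $U\ge\alpha y_2-C$ for some $C$. It is \emph{$(\alpha,M)$-pinned} if in addition $U\le M$ on $\{y_2=0\}$.

\begin{lemma}\label{lem:pinned}
Let $Z$ be $\alpha$-pinned and let $\sigma>0$.
\begin{itemize}
\item[(a)] For every profile $D'$ we have $\st(D'\cup Z^\sigma)\ge\min\{\st(D'),\alpha/\omega(\sigma)\}$.
\item[(b)] If $Z$ is $(\alpha,M)$-pinned, $M>0$ and $H\ge M/\min Q$, then $\st(Z^\sigma\cup\{y_2\le-H\})\ge\alpha/\omega(\sigma)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $D$ be the profile in question. For $|\xi|\le\sigma$, the function $\alpha h_D-U(\cdot+\xi)$ is bounded above, non-positive on $D$ and subharmonic off $D$. Hence it is non-positive. If $y\in\partial D\cap Z^\sigma$, we choose $\xi$ with $y+\xi\in Z$ and obtain
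\[
\alpha|\nabla h_D|(y)\le Q(y+\xi)\le\omega(\sigma)Q(y).
\]
In case (a), the other points of $\partial D$ lie on $\partial D'$, and $h_D\le h_{D'}$. In case (b), the maximum principle in the strip $\{-H<y_2<0\}$ gives $\alpha h_D\le M(y_2+H)/H$. So $\alpha|\nabla h_D|\le\min Q$ on $\{y_2=-H\}$.
\end{proof}

A sequence of profiles is \emph{bounded} if $\sigma$ and $H$ in \eqref{eq:profile} can be chosen independently of $n$. A \emph{local limit} of closed sets $D_n$ is the limit of a subsequence of $D_n-k_n$, where $k_n\in\Z^2$ and $k_n\cdot e$ is bounded. Note that $\st$ is invariant under lattice translations.

\begin{lemma}\label{lem:strength}
Let $D,D'$ be profiles, and let $(D_n)$ be a bounded sequence of profiles.
\begin{itemize}
\item[(a)] We have $\st(D\cup D')\ge\min\{\st(D),\st(D')\}$ and $\st(D^\sigma)\ge\st(D)/\omega(\sigma)$.
\item[(b)] If $D_n\to D$, then $\st(D)\ge\limsup_n\st(D_n)$.
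\item[(c)] If every local limit of $(D_n)$ has strength at least $\alpha$, then $\liminf_n\st(D_n)\ge\alpha$.
\end{itemize}
\end{lemma}
\begin{proof}
The first claim in (a) follows from $h_{D\cup D'}\le\min\{h_D,h_{D'}\}$. The second is Lemma~\ref{lem:pinned}(a) with $Z=D'=D$ and $U=\st(D)h_D$.

If $D_n\to D$, then $h_{D_n}\to h_D$ by Lemma~\ref{lem:usc} and uniqueness. So (b) follows from Lemma~\ref{lem:touch}.

For (c), take $y^n\in\partial D_n$ that realize $\st(D_n)$ up to $1/n$, and let $k_n$ be a lattice point closest to $y^n$. Then apply Lemma~\ref{lem:usc} to $D_n-k_n$ at the points $y^n-k_n$.
\end{proof}

By (b), both terraces of a kink $K$ have strength at least $\st(K)$.

For the rest of the section, $v_n$ are $\eps_n$-stable states converging uniformly to a state $v$, with $\eps_n\to0$. They are locally equi-Lipschitz by Lemma~\ref{lem:lip}. The next statement is essentially known \cite{Feldman}; we include the proof for our definition of $Q^*$.

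\begin{prop}\label{prop:GC}
The state $v$ satisfies \textup{(GC)}.
\end{prop}
\begin{proof}
Let $\zeta=|\zeta|e\ne0$ be a subgradient at a zero, and let $\alpha=\theta|\zeta|$ with $\theta\in(0,1)$. Take $x^n$ from Lemma~\ref{lem:touch}, and let $k_n\in\Z^2$ be closest to $x^n/\eps_n$. A subsequence of $v_n(\eps_n(k_n+\cdot))/\eps_n$ converges to a Lipschitz function $U\in\Sup(\R^2,Q)$ which has a zero and satisfies $U\ge\alpha(y_2-1)$. The function
\[
W=\inf\{U(\cdot+k):\ k\in\Z^2,\ k\cdot e\ge0\}
\]
is a locally uniform limit of finite minima, so it has the same properties. Every point of $\{y_2=0\}$ lies within a fixed distance of a zero of $W$. Hence $\{W=0\}$ is $(\alpha,M)$-pinned for some $M$, and Lemma~\ref{lem:pinned}(b) gives $Q^*(e)\ge\alpha/\omega(\sigma)$. We conclude by letting $\sigma\to0$ and $\theta\to1$.
\end{proof}

\begin{prop}\label{prop:FC}
The state $v$ satisfies \textup{(FC)}.
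\end{prop}
\begin{proof}
Let $e,I,\alpha,\theta$ be as in (FC). Translating $v_n$ by suitable elements of $\eps_n\Z^2$, we may assume that the origin chosen in (FC) is the origin of the lattice. Let $\mm$ be the primitive horizontal lattice vector pointing to the right. Choose a smooth function $\alpha_1$ with $\theta\alpha<\alpha_1<\alpha$ near $[a,b]$. Then choose $\sigma,\gamma>0$ such that
\begin{equation}\label{eq:margin}
\alpha_1(s)/\omega(\sigma)>\theta\alpha(s')\qquad\text{for }s,s'\in[a,b],\ |s-s'|\le2\gamma .
\end{equation}
We pass to subsequences without relabelling.

\smallskip
\emph{Step 1: a lower bound along a microscopic line.} Set
\[
\psi(x_1)=\dist(x_1,[a,b])^4,\qquad t=x_2-\psi(x_1)-\tau,\qquad\varphi_\tau(x)=\alpha_1(x_1)t+t^2 .
\]
Fix a small closed rectangle $N$ with $I$ in its interior. For small $|\tau|$, the function $\varphi_\tau$ is strictly subharmonic on $N$ and strictly decreasing in $\tau$. Moreover $\varphi_0<v$ on $N\setminus I$, and $\varphi_0=v$ at some point of $I$. Hence there are $\tau_n\to0$ such that $\varphi_{\tau_n}\le v_n$ on $N$, with equality at points $x^n\to(t_0,0)\in I$, and $v(t_0,0)=0$. Strict subharmonicity forces $v_n(x^n)=0$.

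Let $I_n$ be the convex hull of $[a,b]\cup\{x^n_1\}$. Since $\psi\le\psi(x_1^n)$ on $I_n$, we have $\varphi_{\tau_n}\ge0$ on the segment $I_n\times\{x^n_2\}$. Let $\delta_n$ be the supremum of $|\partial_1\varphi_{\tau_n}|$ over the $\sqrt{\eps_n}$-neighbourhood of this segment, so that $\delta_n\to0$. Choose integers $L_n\to\infty$ with $L_n(\delta_n+\sqrt{\eps_n})\to0$, and let $k_n\in\Z^2$ be closest to $x^n/\eps_n$. Define
\[
V_n(y)=\frac1{\eps_n}\min_{|i|\le L_n}v_n\big(\eps_n(k_n+i\mm+y)\big),\qquad Z_n=\{V_n=0\}\cap\{y_2\le2\},
\]
for $\eps_n(k_n+y)\in N$. The $V_n$ are equi-Lipschitz supersolutions for $Q$. Since $v_n(x^n)=0$, we have
\begin{equation}\label{eq:central}
V_n(j\mm)\le C\qquad\text{for }|j|\le L_n .
\end{equation}

Put $s_{n,j}=x^n_1+\eps_nj|\mm|$. Let $j_n$ be integers such that $|j_n|\le L_n$ or $s_{n,j_n}\in I_n$, and suppose that $s_{n,j_n}\to s$. We expand $\varphi_{\tau_n}$ to first order from the segment $I_n\times\{x^n_2\}$. After division by $\eps_n$, horizontal displacements of size $O(\eps_nL_n)$ contribute $O(L_n\delta_n)=o(1)$. Therefore
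\begin{equation}\label{eq:lower}
V_n(j_n\mm+y)\ge\alpha_1(s)(y_2-1)-o(1)\qquad\text{locally uniformly in }y .
\end{equation}
If $V_n(j_n\mm)\to\infty$, then $Z_n-j_n\mm\to\emptyset$. If $V_n(j_n\mm)$ stays bounded, a subsequence of $V_n(j_n\mm+\cdot)$ converges. By \eqref{eq:lower} and Lemma~\ref{lem:touch}, every limit of $Z_n-j_n\mm$ is then $\alpha_1(s)$-pinned.

\smallskip
\emph{Step 2: blocks.} Fix a partition $a=t_{-J'}<\dots<t_J=b$ of mesh at most $\gamma$ which contains $t_0$; here $J$ or $J'$ may be zero. Let $B_0=\{j\in\Z:|j|\le L_n\}$. For $1\le i\le J$, let $B_i$ consist of the integers $j>L_n$ with $s_{n,j}\le t_i$ that do not belong to $B_1,\dots,B_{i-1}$. Define $B_{-1},\dots,B_{-J'}$ symmetrically. The length of each block tends to infinity.

We may assume that, for each $i$, the quantity $\max_{j\in B_i}V_n(j\mm)$ either stays bounded or tends to infinity. In the first case we call $B_i$ bounded. The block $B_0$ is bounded by \eqref{eq:central}. Let $B_{-l'},\dots,B_l$ be the maximal run of consecutive bounded blocks containing it. By Step 1 and the Lipschitz bound, there is $M>0$ with the following property:
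\begin{itemize}
\item[$(*)$] if $j_n$ lies in this run, at diverging distance from its ends, and $s_{n,j_n}\to s$, then every limit of $Z_n-j_n\mm$ is $(\alpha_1(s),M)$-pinned.
\end{itemize}
Fix $H=M/\min Q$ and write $\langle Y\rangle=Y^\sigma\cup\{y_2\le-H\}$. This operation is continuous for the convergence of closed sets. As $e$ is rational, in Lemma~\ref{lem:strength}(c) it suffices to consider translations by multiples of $\mm$.

\smallskip
\emph{Step 3: terraces and kinks.} The space of closed sets is a compact metric space. By the pigeonhole principle, each block $B_i$ of the run therefore contains indices $j_i<j_i'$, depending on $n$, with two properties. Their distances from each other and from the ends of the block diverge, and the sets $Z_n-j_i\mm$ and $Z_n-j'_i\mm$ have the same limit. Set
\[
Z_n[j,j']=Z_n\cap\{(j-1)|\mm|\le y_1\le(j'+1)|\mm|\},\qquad Y_i=\bigcup_{h\in\Z}\big(Z_n[j_i,j_i']+h(j_i'-j_i)\mm\big).
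\]
Let $Y_i^-$ and $Y_i^+$ be the corresponding unions over $h\le0$ and over $h\ge0$. Then $\langle Y_i\rangle$ is a terrace. For $-l'<i\le l$, the profile
\[
K_i=\big\langle\,Y_{i-1}^-\cup Z_n[j_{i-1},j_i']\cup Y_i^+\,\big\rangle
\]
is a kink from $\langle Y_{i-1}\rangle$ to $\langle Y_i\rangle$.

At each seam we join, with an overlap, two pieces of $Z_n$ that have the same limit. Hence every local limit of $K_i$ has the form $\langle Z\rangle$, where $Z$ is a limit as in $(*)$ with $j_n\in B_{i-1}\cup B_i$. By Lemmas~\ref{lem:pinned}(b) and~\ref{lem:strength}(c) and by \eqref{eq:margin}, for large $n$ we have $\st(K_i)\ge\theta\alpha$ on $[t_{i-1},t_i]$. In the same way $\st(\langle Y_0\rangle)\ge\theta\alpha(t_0)$, and we regard $\langle Y_0\rangle$ as a kink from itself to itself over $[t_0,t_0]$. We thus have a chain with end nodes $t_{-l'}$ and $t_l$ which sustains $\theta\alpha$.

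\smallskip
\emph{Step 4: closing the chain.} We treat the right end; the left end is symmetric. If $l=J$, then $t_l=b$ and $v(b,0)=0$, because the last block is bounded. In this case there is nothing to prove.

Otherwise, choose $j^\dagger\in B_{l+1}$ with $V_n(j^\dagger\mm)\to\infty$. Let $P=\langle Y_l\rangle$, and fix $k\in\Z^2$ with $\mu:=-k\cdot e>H+2+\sigma$, so that $P+k\subseteq\{y_2\le-H\}$. Let $g_n$ be smooth and non-increasing, equal to $-H$ near $-\infty$ and to $-H-\mu$ for $y_1\ge j_l|\mm|$, with $g_n',g_n''\to0$ uniformly. For large $n$, the set
\[
K=\big(Y_l^-\cup Z_n[j_l,j^\dagger]\big)^\sigma\cup(P+k)\cup\{y_2\le g_n(y_1)\}
\]
is a kink from $P$ to $P+k$, and these kinks form a bounded sequence.

Consider a limit of $K-j_n\mm$, and let $P_\infty$ be the corresponding limit of $P+k-j_n\mm$. There are two cases.
\begin{itemize}
\item If $j_n-j_l$ is bounded above, the limit is $Z^\sigma\cup\{y_2\le-H'\}\cup P_\infty$, with $H'\ge H$ and $Z$ as in $(*)$.
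\item If $j_n-j_l\to+\infty$, the limit is $Z^\sigma\cup P_\infty$, with $Z$ empty or $\alpha_1(s)$-pinned. The cut at $j^\dagger$ is not seen, because $Z_n-j^\dagger\mm\to\emptyset$.
\end{itemize}
In both cases, $P_\infty$ is a lattice translate of some $\langle Z'\rangle$ with $Z'$ as in $(*)$. All the positions $s$ involved lie within $\gamma$ of $t_l$. Lemmas~\ref{lem:pinned} and~\ref{lem:strength}, together with \eqref{eq:margin}, give $\st(K)\ge\theta\alpha(t_l)$ for large $n$. Appending $K$ over $[t_l,t_l]$ closes the chain on the right. It remains to fix one sufficiently large $n$.
\end{proof}

\section{Construction of stable states}\label{sec:construction}

We first describe the barriers, and then use them in a constrained minimisation problem.

\begin{defi}
A non-negative $z\in C(G)$ is \emph{$\eps$-minimal} in $G$ if the following holds for every open rectangle $N$ with $\overline N\subset G$. If $\phi\in C(\overline N)$ is non-negative, belongs to $\Sup(N\cap\{z>0\},Q_\eps)$ and satisfies $\phi\ge z$ on $\partial N$, then $\phi\ge z$ in $N$.
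\end{defi}

If $z$ is $\eps$-minimal and $x\in\eps\Z^2$, then $z(x+r\,\cdot)/r$ is $(\eps/r)$-minimal in the rescaled domain.

\begin{defi}
Fix a normal $e$. Let $g\in C^2(\R)$ have compactly supported derivative, and let $\beta$ be smooth and positive near $[a,b]$. The pair $(g,\beta)$ is \emph{feasible} on $[a,b]$ if there are $\sigma,H>0$ with the following property. For all positive sequences $\eps_n,\eta_n\to0$, setting $G_n(y_1)=\eta_ng(\eps_ny_1)/\eps_n$, there are $\sigma$-thick sets $D_n$, defined for large $n$, such that:
\begin{itemize}
\item[(i)] $\{y_2\le G_n(y_1)-H\}\subseteq D_n\subseteq\{y_2\le G_n(y_1)+H\}$;
\item[(ii)] if $k_n\in\Z^2$ stays at bounded distance from the graph of $G_n$, and $\eps_nk_n\to(s,0)$ with $s\in[a,b]$ along a subsequence, then every limit of $D_n-k_n$ along it has strength greater than $\beta(s)$.
\end{itemize}
\end{defi}

The limits in (ii) are profiles, by (i) and because $G_n'\to0$ uniformly.

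\begin{lemma}\label{lem:cut}
Let $\eps_n\to0$, and let $z_n$ be $\eps_n$-minimal in a neighbourhood of $I=[a,b]\times\{0\}$. Assume that $z_n\to z$ uniformly there and that $F_n:=\overline{\{z_n>0\}}\to F$. Let $(g,\beta)$ be feasible on $[a,b]$, and suppose that:
\begin{itemize}
\item near $I$ we have $F\subseteq\{x_2\ge0\}$ and $z\le\theta\beta(x_1)x_2^+$, for some $\theta\in(0,1)$;
\item for each $s\in\{a,b\}$, either $g(s)<0$ or $(s,0)\notin F$.
\end{itemize}
Then $(s,0)\notin F$ for every $s\in(a,b)$ with $g(s)>0$.
\end{lemma}
\begin{proof}
Suppose the contrary. Fix $\theta'\in(\theta,1)$, and let $N=(a,b)\times(-\delta,\delta)$ with $\delta$ small. For every small $\eta>0$, the hypotheses give
\[
z<\theta'\beta(x_1)\big(x_2-\eta g(x_1)\big)\qquad\text{on the compact set }F\cap\partial N .
\]
Moreover, $F\cap N$ contains a point with $x_2<\eta g(x_1)$. We can therefore choose $\eta_n\to0$ so slowly that, for large $n$,
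\begin{gather}
z_n<\theta'\beta(x_1)\big(x_2-\eta_ng(x_1)-H\eps_n\big)\quad\text{on }F_n\cap\overline N\cap(\partial N)^{\sqrt{\eps_n}},\label{eq:bdry}\\
F_n\cap N\cap\{x_2<\eta_ng(x_1)-H\eps_n\}\ne\emptyset.\label{eq:inside}
\end{gather}

Let $D_n$ be given by feasibility. By \eqref{eq:bdry} and (i), the set $F_n\cap\eps_nD_n\cap\overline N$ stays at distance at least $\sqrt{\eps_n}$ from $\partial N$. In particular, there is $\phi_n\in C(\overline N)$ which equals $z_n$ on $\partial N$, vanishes on $\eps_nD_n$, and is harmonic elsewhere in $N$.

Set $t=x_2-\eta_ng(x_1)+H\eps_n$ and $\Psi_n=\beta(x_1)t-t^2$. Then $\Delta\Psi_n=\beta''t-2+O(\eta_n)<0$ in $N$. Off $\eps_nD_n$ we have $t>0$ and $\Psi_n\ge\theta'\beta t$. By \eqref{eq:bdry} and the maximum principle,
\begin{equation}\label{eq:major}
\phi_n\le\Psi_n^+\le\beta(x_1)\,t^+\qquad\text{in }N .
\end{equation}

We claim that $\phi_n\in\Sup(N\cap\{z_n>0\},Q_{\eps_n})$ for large $n$. If not, along a subsequence there are points $x^n\in N\cap F_n\cap\eps_n\partial D_n$ with $|\nabla\phi_n|(x^n)>Q(x^n/\eps_n)$ and $x^n\to(s,0)$. Let $k_n\in\Z^2$ be closest to $x^n/\eps_n$. We may assume that $x^n/\eps_n-k_n\to y^*$ and that $D_n-k_n\to D$, where $\st(D)>\beta(s)$.

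The functions $\phi_n(\eps_n(k_n+\cdot))/\eps_n$ are defined on discs invading the plane. By \eqref{eq:major} and Lemma~\ref{lem:usc}, a subsequence converges to a function $h\le\beta(s)(y_2+C)^+$ which vanishes on $D$, is harmonic off $D$, and satisfies $|\nabla h|(y^*)\ge Q(y^*)$. Liouville's theorem gives $h\le\beta(s)h_D$. Hence
\[
Q(y^*)\le\beta(s)|\nabla h_D|(y^*)\le\frac{\beta(s)}{\st(D)}\,Q(y^*)<Q(y^*),
\]
which is absurd. This proves the claim.

Minimality now gives $z_n\le\phi_n$, so $z_n=0$ on $N\cap\eps_nD_n$. By (i), this contradicts \eqref{eq:inside}.
\end{proof}

\begin{lemma}\label{lem:irr}
Let $e$ be irrational, and let $\beta\in(0,Q^*(e))$ be a constant. Then $(g,\beta)$ is feasible for every $g$ and every interval.
\end{lemma}
\begin{proof}
Choose a profile $D$ and $\sigma>0$ with $\st(D)/\omega(\sigma)>\beta$. For $\tau\in\R$, let $E_\tau$ be the closure of $\bigcup\{D+k:\ k\in\Z^2,\ k\cdot e\le\tau\}$. By Lemma~\ref{lem:strength}(a),(b), it is a profile with $\st(E_\tau)\ge\st(D)$. It lies between $\{y_2\le\tau-H\}$ and $\{y_2\le\tau+H\}$, and $E_\tau+k=E_{\tau+k\cdot e}$ for $k\in\Z^2$. The family is increasing in $\tau$, so it is continuous at some $\tau_0$.

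Choose $L_n\to\infty$ with $L_n\|G_n'\|_\infty\to0$, and set $\tau_{n,i}=G_n(3iL_n)$ for $i\in\Z$. The horizontal flow on $\R^2/\Z^2$ is minimal. Hence there are $\delta_n\to0$ such that every horizontal segment of length $L_n$ passes within $\delta_n$ of $\Z^2$. Pick $k_{n,i}\in\Z^2$ within $\delta_n$ of $[3iL_n,(3i+1)L_n]\times\{\tau_{n,i}-\tau_0\}$, and let $c_{n,i}$ be its horizontal coordinate. Define $D_n=Y_n^\sigma$, where
\[
Y_n=\bigcup_{i\in\Z}E_{\tau_{n,i}}\cap\{c_{n,i}-1\le y_1\le c_{n,i+1}+1\}.
\]
Property (i) is clear.

Seen from $k_{n,i}$, the two sets joined at the $i$-th seam are $E_{\tau_{n,i-1}-k_{n,i}\cdot e}$ and $E_{\tau_{n,i}-k_{n,i}\cdot e}$. Both converge to $E_{\tau_0}$, uniformly in $i$. The distance between consecutive seams diverges. Hence every limit in (ii) has the form $E^\sigma$, where $E$ is a limit of sets $E_\tau$ with bounded $\tau$. By Lemma~\ref{lem:strength}, its strength is at least $\st(D)/\omega(\sigma)>\beta$.
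\end{proof}

\begin{lemma}\label{lem:rat}
Let $e$ be rational, let $\gamma>0$, and consider a chain. If it is closed on the right, set $b'=s_m+2\gamma$, and otherwise set $b'=s_m$. Define $a'$ symmetrically, and assume that $a'<b'$. Let $g\in C^2(\R)$ equal $1$ on $[s_0-\gamma,s_m+\gamma]$. On a closed side, let $g$ pass monotonically to $-1$, which is its value from $b'$ (or $a'$) outwards. On a side that is not closed, let $g$ remain equal to $1$. Suppose that $\beta$ is smooth and positive, with $\st(K_i)>\beta$ on $[s_{i-1}-2\gamma,s_i+2\gamma]$ for all $i$. Then $(g,\beta)$ is feasible on $[a',b']$.
\end{lemma}
\begin{proof}
Translating a kink by a multiple of a common horizontal period of $P_0,\dots,P_m$ does not change its terraces. We use this to place $K_i$ at bounded distance from the abscissa $s_i/\eps_n+i/\sqrt{\eps_n}$.

Suppose that the chain is closed on the right, with $P_m=P_{m-1}+k$. For $j\ge1$, the set $K_m+jk$ is a kink from $P_m+(j-1)k$ to $P_m+jk$. We place it at bounded distance from the first abscissa to the right of $s_m/\eps_n$ at which $G_n=\eta_n/\eps_n+j\,k\cdot e$, for all $j$ for which this value is attained. Consecutive abscissas are at least $c/\eta_n$ apart. We proceed symmetrically if the chain is closed on the left.

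The distances between consecutive kinks diverge, and consecutive kinks share a terrace. For large $n$ we can therefore join them along these terraces, and continue by the outermost terraces. The resulting set is $\sigma$-thick for a fixed $\sigma$. Let $D_n$ be its translate by a lattice point closest to $(0,\eta_n/\eps_n)$. Then (i) holds. Every limit in (ii) is a lattice translate of some $K_i$, or of one of its terraces, with $s\in[s_{i-1}-2\gamma,s_i+2\gamma]$. This gives (ii).
\end{proof}

The next proposition is the core of the argument.

\begin{prop}\label{prop:recovery}
Let $v$ be a $0$-stable state with datum $w$, let $Z=Z(v)$, and let $\theta\in(0,1)$. For every sufficiently small $r>0$ there is $\eps_0>0$ with the following property. For all $\eps\in(0,\eps_0)$, there is an $\eps$-stable state $z_\eps$ with
\begin{equation}\label{eq:sandwich}
\hh_{Z^{2r},\theta w}\le z_\eps\le\hh_{Z^r,\theta w}.
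\end{equation}
\end{prop}
\begin{proof}
We may assume that $Z\ne\emptyset$. Fix $\theta_0\in(\theta,1)$. Take $r<\frac15\dist(Z,\partial\Omega)$ so small that, with $\Omega'=\{x\in\Omega:\dist(x,\partial\Omega)>2r\}$,
\begin{equation}\label{eq:collar}
\hh_{\emptyset,\theta w}\le\theta_0\,v(\cdot-p)\qquad\text{on }\partial\Omega',\text{ for all }|p|\le2r .
\end{equation}
This is possible by uniform continuity.

\smallskip
\emph{Step 1: a constrained problem.} Consider the states that satisfy \eqref{eq:sandwich} and belong to $\Sup(\Omega\setminus Z^r,Q_\eps)$. This class contains $\hh_{Z^r,\theta w}$. Its elements are locally Lipschitz, uniformly in $\eps$. Indeed, when the nearest zero lies outside $Z^r$ we use Lemma~\ref{lem:lip}, and otherwise we use the bound $\hh_{Z^r,\theta w}\le C\dist(\cdot,Z^r)$. By \eqref{eq:sandwich} they are also equicontinuous at $\partial\Omega$. The class is therefore compact, and we let $z_\eps$ minimise $\int_\Omega z$ in it.

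This function is $\eps$-minimal in $G=\{\dist(\cdot,Z)<2r\}$. To see it, let $N$ and $\phi$ be as in the definition. Let $\tilde z$ equal $\min\{z_\eps,\phi\}$ in $N$ and $z_\eps$ elsewhere. Then $\tilde z\le z_\eps$, with equality on $\partial N$ and on $Z(z_\eps)$. It follows that $\tilde z\in\Sup(\Omega\setminus Z^r,Q_\eps)$. The additional zeros of $\tilde z$ lie in $Z^{2r}$. Hence the state associated with $\tilde z$ by Lemma~\ref{lem:replace} belongs to the class and lies below $\tilde z$. It must equal $z_\eps$, which gives $z_\eps\le\phi$ in $N$.

If $\overline{\{z_\eps>0\}}$ does not meet $Z^r$, then $z_\eps$ is $\eps$-stable. Assume, for a contradiction, that it meets $Z^r$ along a sequence $\eps_n\to0$. We may suppose that $z_n:=z_{\eps_n}\to z$ uniformly and that $\overline{\{z_n>0\}}\to F$. Then $z$ is a locally Lipschitz state which vanishes off $F$. The compact set
\[
\Delta=\{x-y:\ x\in F,\ y\in Z\}
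\]
satisfies $\dist(0,\Delta)=r$.

If $|p|\le2r$ and $p\notin\Delta$, then $z$ vanishes on $Z+p$. By \eqref{eq:collar} and the maximum principle,
\begin{equation}\label{eq:order}
z\le\theta_0\,v(\cdot-p)\qquad\text{in }\Omega'.
\end{equation}
For $|q|\le r/5$, set $d(q)=\dist(q,\Delta)$, and let $p=q+d(q)e$ be a point of $\Delta$ nearest to $q$. Then $|p|<3r/2$, and \eqref{eq:order} holds for this $p$ by continuity.

\smallskip
\emph{Step 2: every such direction $e$ is rational.} Write $p=x^0-y^0$ with $x^0\in F$ and $y^0\in Z$, so that $x^0\in G$. The set $F$ avoids the open disc of radius $d(q)$ centred at $x^0-d(q)e$. By \eqref{eq:expansion},
\[
z(x^0+\xi)=\beta_0\,\xi_2^++o(|\xi|)
\]
for some $\beta_0\ge0$. By \eqref{eq:order}, the vector $(\beta_0/\theta_0)e$ is a subgradient of $v$ at $y^0$. So (GC) gives $\beta_0\le\theta_0Q^*(e)<Q^*(e)$.

Let $x^n\in\eps_n\Z^2$ be closest to $x^0$, and let $r_n\to0$ slowly enough. Then $\eps_n/r_n\to0$, and the $(\eps_n/r_n)$-minimal functions $z_n(x^n+r_n\,\cdot)/r_n$ converge locally uniformly to $\beta_0x_2^+$. Along a subsequence, their supports converge to a subset of $\{x_2\ge0\}$ which contains $0$.

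Choose $\beta\in(\beta_0,Q^*(e))$, and choose $g$ with $g(0)>0$ and $g(\pm1)<0$. If $e$ were irrational, $(g,\beta)$ would be feasible on $[-1,1]$ by Lemma~\ref{lem:irr}. This would contradict Lemma~\ref{lem:cut}.

\smallskip
\emph{Step 3: a flat contact.} By Step 2, the disc $\{|q|\le r/5\}$ is covered by the countably many closed sets $\{q:\ q+d(q)e\in\Delta\}$ with $e$ rational. By Baire's theorem, one of them contains a subdisc $B_\rho(q_0)$; we fix the corresponding $e$. On this subdisc $\nabla d=-e$ almost everywhere, so $d$ is constant along horizontal segments. Set $p=q_0+d(q_0)e$. The points $q+te$, with $q\in B_\rho(q_0)$ and $0\le t<d(q)$, do not belong to $\Delta$. Since $\rho\le r/5<d(q_0)$, they cover the open lower half of $B_\rho(p)$. Therefore
\begin{equation}\label{eq:flat}
x\in F,\quad y\in Z+p,\quad|x-y|<\rho\qquad\Longrightarrow\qquad x_2\ge y_2 .
\end{equation}

Let $\tilde v=v(\cdot-p)$ and $C=F\cap(Z+p)$, which is not empty. Translating $z_n$ by elements of $\eps_n\Z^2$, we may assume that $0\in C$. Let $[a_0,b_0]\times\{0\}$ be the component of $C\cap\{x_2=0\}$ that contains $0$; it may be a single point. The rectangle
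\[
N=(a_0-\rho/2,\,b_0+\rho/2)\times(-\rho/2,\,\rho/2)
\]
has its closure in $G$. By \eqref{eq:flat}, in $\overline N$ we have $F\subseteq\{x_2\ge0\}$ and $Z+p\subseteq\{x_2\le0\}$.

Let $\varphi$ be the bounded harmonic function in the upper half of $N$ with boundary values $0$ on the bottom side and $\tilde v$ on the other sides. By \eqref{eq:order} and the maximum principle, $z\le\theta_0\varphi$ and $\varphi\le\tilde v$ there. The function $\mu=\partial_2\varphi(\cdot,0)$ is smooth and positive on $(a_0-\rho/2,b_0+\rho/2)$. Fix $\theta_1\in(0,1)$ with $\theta_1^4>\theta_0$. Near each compact part of the open bottom side, we have
\begin{equation}\label{eq:slopes}
\tilde v\ge\theta_1\mu(x_1)x_2,\qquad z\le(\theta_0/\theta_1)\,\mu(x_1)x_2^+ .
\end{equation}

\smallskip
\emph{Step 4: the facet condition excludes the contact.} Choose $\gamma\in(0,\rho/6)$ such that $\theta_1\mu(s)<\mu(s')$ whenever $s,s'\in[a_0-3\gamma,b_0+3\gamma]$ and $|s-s'|\le2\gamma$. By the maximality of $[a_0,b_0]$, there are $a\in(a_0-\gamma,a_0)$ and $b\in(b_0,b_0+\gamma)$ such that $(a,0)$ and $(b,0)$ are not in $C$.

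We apply (FC) to $\tilde v$ on $[a,b]\times\{0\}$, and obtain a chain that sustains $\theta_1^2\mu$. Let $a',b',g$ be as in Lemma~\ref{lem:rat}, and set $\beta=\theta_1^3\mu$. Then $(g,\beta)$ is feasible on $[a',b']$.

If the chain is closed on the right, then $g(b')<0$. If it is not, then $b'=b$ and $(b,0)\in Z+p$; since $(b,0)\notin C$, we get $(b',0)\notin F$. The same holds on the left. By \eqref{eq:slopes}, Lemma~\ref{lem:cut} applies, with $\theta_0/\theta_1^4$ in place of $\theta$.

Finally, $s_0-\gamma<b_0$ and $s_m+\gamma>a_0$. So there is a point $s\in[a_0,b_0]\cap[s_0-\gamma,s_m+\gamma]$. It lies in $(a',b')$, and it satisfies $g(s)=1$ and $(s,0)\in F$. This contradicts Lemma~\ref{lem:cut}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:static}}
Propositions~\ref{prop:GC} and~\ref{prop:FC} show that (1) implies (2), and clearly (3) implies (1). Assume (2), and let $Z=Z(v)$, which we may suppose non-empty. The maximum principle gives
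\[
\theta\Big(v-\max_{Z^{2r}}v\Big)\le\hh_{Z^{2r},\theta w}\le\hh_{Z^r,\theta w}\le v .
\]
Thus (3) follows from Proposition~\ref{prop:recovery}, letting $\theta\to1$ and $r\to0$ slowly as $\eps\to0$.\qed

\subsection{Proof of Theorem~\ref{thm:evolution} and Corollary~\ref{cor:perron}}

\begin{proof}[Proof of Theorem~\ref{thm:evolution}]
(a) As in Proposition~\ref{prop:exist}, for each $s$ the states $u_\eps(s)$ lie in a compact subset of $C(\overline\Omega)$. Fix $t$ and a sequence $\eps_n\to0$ along which $u_{\eps_n}(t)$ converges. By Tychonoff's theorem, the families $(u_{\eps_n}(s))_s$ have a cluster point $(\tilde u(s))_s$. Each $\tilde u(s)$ is $0$-stable by Theorem~\ref{thm:static}, has its glued region in $Z_0$, and the family satisfies \eqref{eq:irr}. So $\tilde u$ is admissible for $\eps=0$, and
\[
\lim_nu_{\eps_n}(t)=\tilde u(t)\ge u_0(t).
\]

For the upper bound, choose $\theta\in(0,1)$ and times $0=t_0<\dots<t_m=T$ such that $w(t)\le\theta w'(t_i)$ for $t\in[t_i,t_{i+1}]$. Let $Y_i=Z(u_0'(t_i))$, and let $r_i=2^{-i}r$, where $r$ is small and $(Z_0')^{2r}\subseteq Z_0$. For small $\eps$, Proposition~\ref{prop:recovery} gives $\eps$-stable states $z^i_\eps$ with
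\[
\hh_{Y_i^{2r_i},\,\theta w'(t_i)}\le z_\eps^i\le\hh_{Y_i^{r_i},\,\theta w'(t_i)} .
\]
Since $Y_{i+1}^{2r_{i+1}}\subseteq Y_i^{r_i}$, \eqref{eq:comp} yields $Z(z^{i+1}_\eps)\subseteq Z(z^i_\eps)\subseteq Z_0$. Consider the family that equals $\hh_{Z(z_\eps^i),w(t)}$ for $t\in[t_i,t_{i+1})$, the last interval being closed. By Lemma~\ref{lem:replace}, it is admissible for the data $(w,Z_0)$. Hence, for such $t$, the state $u_\eps(t)$ vanishes on $Y_i\supseteq Z(u_0'(t))$. Now \eqref{eq:comp} gives $u_\eps(t)\le u_0'(t)$.

(b) Write $Z^\lambda(t)=Z(u_0^\lambda(t))$, where $\lambda$ is an index, and set
\[
\Phi(\lambda,t)=|A^\lambda_0(t)|+\int_\Omega\hh_{Z^\lambda(t),1}\,dx .
\]
Both terms are non-decreasing in $t$, and by (a) also in $\lambda$. For all but countably many $\lambda$, we have $\Phi(\lambda+,s)=\Phi(\lambda,s)$ at every rational time $s$. For such $\lambda$, monotonicity gives $\Phi(\lambda+,t)=\Phi(\lambda,t)$ at every $t<T$ at which $\Phi(\lambda,\cdot)$ is continuous.

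Fix such a pair $(\lambda,t)$, and let $\lambda'\downarrow\lambda$. Then $|A_0^{\lambda'}(t)\setminus A_0^\lambda(t)|\to0$. The maximum principle gives
\[
0\le u_0^{\lambda'}(t)-u_0^\lambda(t)\le\|w^{\lambda'}-w^\lambda\|_\infty+\|w^\lambda\|_\infty\big(\hh_{Z^{\lambda'}(t),1}-\hh_{Z^\lambda(t),1}\big).
\]
So $u_0^{\lambda'}(t)\to u_0^\lambda(t)$ in $L^1(\Omega)$, and hence uniformly by equicontinuity. By (a), $u^\lambda_\eps(t)\to u_0^\lambda(t)$ uniformly. Finally, $A^\lambda_\eps(t)$ eventually contains any compact subset of $A_0^\lambda(t)$, and it is eventually contained in $A_0^{\lambda'}(t)$ for any $\lambda'>\lambda$. This gives the convergence in measure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:perron}]
Fix $\lambda_0>0$. Let $u$ be $\eps$-stable, $\eps\ge0$, with datum at least $\lambda_0w$. Suppose that $d=\dist(Z(u),\partial\Omega)$ is small, and let $x$ be the midpoint of a segment that realizes this distance. The exterior cone condition gives $u(x)\ge c(\Omega)\lambda_0\min w$, while Lemma~\ref{lem:lip} gives $u(x)\le Cd\max Q$. Hence $d\ge d_0$, for some $d_0>0$ independent of $u$ and $\eps$.

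For $\lambda>\lambda_0$, take the constant load $\lambda w$ and $Z_0^\lambda=\{x\in\Omega:\dist(x,\partial\Omega)\ge d(\lambda)\}$, where $d(\lambda)\in(0,d_0)$ is strictly increasing. The constraint $Z(u)\subseteq Z_0^\lambda$ is then automatic. So, for every $\eps\ge0$, the Griffith evolution is constant in time and equals the least $\eps$-stable state. We conclude by Theorem~\ref{thm:evolution}(b), letting $\lambda_0\to0$ along a sequence.
\end{proof}

\end{document}
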